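\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Blow up limits of immersed mean convex flows]
{Translating solitons and blow up limits of immersed mean convex mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $2\le n\le 9$, every smooth blow up limit of the mean curvature flow of a closed immersed mean convex hypersurface in $\R^{n+1}$ is either the product of a plane curve with $\R^{n-1}$ or is convex and noncollapsed. The main step is to show that among the convex ancient solutions in a slab, only the grim cylinder can occur. In $\R^3$ it follows that the only nonflat translating solitons which model singularities are the bowl soliton and the grim cylinders. The locally strictly convex solitons over strips never do.
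\end{abstract}

\maketitle

\section{Introduction}

Let $F:M^n\times[0,T)\to\R^{n+1}$ be the mean curvature flow of a closed connected \emph{immersed} hypersurface with $H>0$, where $T$ is the first singular time. Given $p_i\in M$, $t_i\to T$ and $\lambda_i\to\infty$, set
\begin{equation}\label{blowup}
F_i(p,t)=\lambda_i\big(F(p,t_i+\lambda_i^{-2}t)-F(p_i,t_i)\big).
\end{equation}
By a \emph{blow up limit} we mean a smooth pointed limit $F_\infty:M_\infty\times(-\infty,0]\to\R^{n+1}$ of such a sequence which is complete and connected, with curvature bounded on compact time intervals. Huisken and Sinestrari \cite{HS1}, \cite{HS2} proved that a blow up limit is weakly convex, and so is the product of a Euclidean space with a locally strictly convex flow. They also showed that at a type II singularity some blow up limit is a nonflat translating soliton. This leaves the problem of deciding which convex solutions, and in particular which translating solitons, actually occur.

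The simplest translating solitons are the grim cylinder $\Gamma\times\R^{n-1}$, where $\Gamma$ is a grim reaper curve, and the products of a rotationally symmetric bowl soliton with a Euclidean factor. White \cite{Wh03} conjectured that these are the only convex ones, and suggested that the statement might hold for blow up limits even if it failed in general. It does fail in general, since Wang \cite{Wang} constructed locally strictly convex solitons in slabs for every $n\ge2$.

In $\R^3$ all the candidates are now known. Spruck and Xiao \cite{SX} proved that a complete immersed two-sided mean convex translating soliton is convex, and that the strictly convex ones over strips are asymptotic to two tilted grim cylinders. These ``$\Delta$-wings'' exist in every strip of width greater than $\pi$ \cite{BLT1}, \cite{HIMW}. Hoffman, Ilmanen, Mart\'in and White \cite{HIMW} showed that they complete the list. There are also many convex ancient solutions in slabs which do not translate \cite{BLT3}.

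If the flow is embedded, no nonflat solution in a slab is a blow up limit. This is a central point of White's regularity theory \cite{Wh00}, \cite{Wh03}. It also follows from the noncollapsing property \cite{SW}, \cite{An}, \cite{HK}, which provides interior and exterior tangent balls of radius $\alpha/H$. Bourni, Langford and Lynch \cite{BLL} reached the same conclusion for immersed flows that are $(n-1)$-convex; see also \cite{BN}. For surfaces this hypothesis is convexity. Under mean convexity alone, collapsing does occur, because a contracting loop forms a cusp modeled on the grim reaper \cite{Ang}, \cite{BLL}. The methods just mentioned exclude all solutions in slabs together, and so cannot separate the grim cylinder from the others.

Our main result is that the grim cylinder is the only exception.

\begin{theorem}\label{main}
Let $2\le n\le9$. Suppose that a nonflat blow up limit of a closed immersed mean convex flow in $\R^{n+1}$ consists of embedded convex hypersurfaces lying in a fixed slab. Then it is a grim cylinder.
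\end{theorem}

If the locally strictly convex factor of a blow up limit has dimension at least two, it is embedded as the boundary of a convex set by Sacksteder's theorem \cite{Sa}. A nonflat convex ancient solution sweeps out either a slab or all of $\R^{n+1}$ \cite{Wang}, and in the second case it is noncollapsed \cite{BN}, \cite{BLL}. This gives

\begin{corollary}\label{cor1}
Let $2\le n\le 9$. Every blow up limit of a closed immersed mean convex flow in $\R^{n+1}$ is either\\
i. a product $\Gamma_t\times\R^{n-1}$, where $\Gamma_t$ is a flow of plane curves, or\\
ii. an embedded convex noncollapsed flow.\\
In particular a nonflat translating blow up limit is a grim cylinder or an entire convex graph.
\end{corollary}

The flows in part ii.\ are the models of the embedded theory; see Bamler and Lai \cite{BaL} for their classification in all dimensions. In $\R^3$, a noncompact strictly convex one is the bowl soliton, by Brendle and Choi \cite{BC}. If a blow up limit is compact, then $F(\cdot,t)$ is eventually convex and the limit is round by \cite{Hu}. We thus obtain the statement proposed by White in $\R^3$, with no assumption of embeddedness.

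\begin{corollary}\label{cor2}
Every blow up limit of a closed immersed mean convex flow in $\R^3$ is a shrinking sphere, a bowl soliton or a product $\Gamma_t\times\R$. The only nonflat translating solitons among them are the bowl soliton and the grim cylinders, and every type II singularity has one of these as a blow up limit.
\end{corollary}

\begin{remark}
The bound $n\le9$ is used only once, in \eqref{hardy}. We do not know whether Theorem \ref{main} holds for $n\ge10$. For $n\ge3$ we also do not decide which of the noncollapsed solitons occur.
\end{remark}

Here is the idea of the proof. From far away, a solution in a slab looks like two flat sheets joined along a fold, and the fold moves with speed $\pi$ divided by the gap between the sheets. Unless the solution is a grim cylinder, the fold has a corner. As in \cite{Wh00}, the gap approximately solves the heat equation. For an embedded flow it is positive, and this forces it to be constant. For an immersed flow the sheets may cross, so we follow them back in time to the scale at which the gap begins to vary. There the fold is described by an eikonal equation. Since the flow is smooth, the fold cannot reach the set where the sheets cross, and we show that this is incompatible with a corner.

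The paper is organized as follows. In section \ref{arrival} we view the arrival time as a function on a flat manifold and prove two comparison lemmas. In section \ref{sheets} we use them to extend a flat sheet backward in time, whatever other sheets may cross it. Section \ref{fold} gives sharp upper and lower bounds for the speed of a fold, and section \ref{eik} contains the rigidity theorem for the eikonal equation. Theorem \ref{main} is proved in section \ref{proof}.

\section{The arrival time of an immersed flow.}\label{arrival}

Let $\nu$ be the unit normal with $\partial_tF=-H\nu$, and write $M_t=M\times\{t\}$. The maximum principle, the monotonicity formula and the evolution of area (see \cite{E}) give constants $H_0>0$ and $C_0\ge 1$ such that $H\ge H_0$ and
\begin{equation}\label{basic}
|A|\le C_0H,\qquad |M_t\cap B_R|+\int_{t-R^2}^t\int_{M_s\cap B_R}H^2\le C_0R^n .
\end{equation}
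Here $B_R$ is any ball, $t\ge R^2$, and area is counted with multiplicity.

Since $H>0$, the map $F$ is a local diffeomorphism from $\cN=M\times(0,T)$ to $\R^{n+1}$. We give $\cN$ the induced flat metric and set $u(p,t)=t$. Then $Du=-\nu/H$, and $D^2u=-A/H$ along the level sets. Hence
\begin{equation}\label{level}
\tr\big(D^2u|_{Du^\perp}\big)=-1,\qquad |D^2u(w,w)|\le C_0|w|^2\quad\text{for } w\perp Du .
\end{equation}
A \emph{lift} of a set or a path in $\R^{n+1}$ means a continuous lift through $F$. A lift of a connected set is determined by one of its points. Since $M$ is compact, the lift of a homotopy can be continued as long as $u$ stays in a compact subinterval of $(0,T)$.

The exterior half of Andrews' noncollapsing theorem survives in this setting. (For Alexandrov immersions, compare \cite{LM}.) To state it, attach to $\cN$ a thin collar on the outer side of $M_0$, and extend $u$ continuously to be negative there.

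\begin{lemma}\label{ball}
There is $\alpha>0$ such that for every $q\in\cN$, the closed ball of radius $\alpha/H(q)$ centered at $F(q)+\alpha\nu(q)/H(q)$ has a lift through $q$ on which $u<u(q)$ except at $q$.
\end{lemma}

\begin{proof}
We prove this with $\alpha(t)=\alpha_0/(1+t)$. Choose $\alpha_0$ so small that $\alpha_0C_0<1$, that the statement holds at $t=0$, and that $2\alpha_0/H_0$ is less than the width of the collar. Since $\alpha|A|<H$, the statement is open in $t$. At a first time $t_*$ of failure the balls still lift to $\{u\le t_*\}$, and the ball of some $(p_*,t_*)$ has a second point $(p'_*,t_*)$ on its boundary, with a different image. Consider
\[
Z(p,p',t)=\tfrac12H(p,t)|F(p',t)-F(p,t)|^2-\alpha(t)\langle F(p',t)-F(p,t),\nu(p,t)\rangle .
\]
It vanishes at $(p_*,p_*',t_*)$. It is nonnegative nearby for $t\le t_*$, since otherwise the lifted ball of $(p,t)$ would contain $(p',t)$ in its interior. Andrews' computation \cite{An} involves only neighborhoods of the two points. It shows that for constant $\alpha$ one has $\partial_tZ\ge0$ at such a vanishing spatial minimum. As $\alpha'<0$ we get $\partial_tZ>0$, a contradiction.
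\end{proof}

We call this lift the \emph{exterior ball} of $q$.

From now on $F$ denotes a parabolic rescaling of the flow about a time close to $T$, and all lengths considered are small in the original units. The constants $C_0$ and $\alpha$ are unchanged by rescaling. In the original units $|Du|\le1/H_0$, so the lifts we use stay at original times greater than $T/2$. We discard earlier times when choosing paths or forming components. To continue a lift it is therefore enough to bound $u$ from above.

The next lemma uses the pinching in \eqref{level} to let curves serve as barriers, in the spirit of \cite{AS}. The flow of curves in its proof is the one of Altschuler and Grayson \cite{AG}. No bound on the length of the curve is assumed.

\begin{lemma}\label{curve}
For every $\theta>0$ there is $C$ with the following property. Let $\gamma$ be a path in $\{u\le t\}$ whose image lies in a ball of radius $R$, and suppose the flow exists at time $t+CR^2$. Then the endpoints of $\gamma$ are joined by a path in $\{u\le t+CR^2\}$ whose image lies in the convex hull of $F(\gamma)$ and within $\theta R$ of the segment between its ends. For a smooth family of paths $\gamma$, the new paths form a continuous family.
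\end{lemma}

\begin{proof}
We may assume that the ball is $B_1(0)$ and that $c=F\circ\gamma:[0,1]\to B_1$ is smooth and constant near its ends. Keeping the ends fixed, solve
\[
\mathcal Dc=0,\qquad \mathcal D=\partial_\tau-(1+|c_s|^2)^{-1}\partial_s^2 .
\]
Each component of $c_s$ solves a scalar equation in divergence form with Neumann conditions. So $c_s$ is bounded and H\"older continuous, and the solution exists for all $\tau$ and depends continuously on the data. It stays in the convex hull by the maximum principle.

The function $\psi=4-s^2-|c|^2$ takes values in $[2,4]$ and $\mathcal D\psi=2$, so $\mathcal D(e^{-\tau/2}\psi)\ge0$. Hence $l(c)\le4e^{-\tau/2}$ for every affine function $l$ with unit gradient that is nonpositive at the ends. Thus the curve is within $4e^{-\tau/2}$ of the segment.

Now lift the homotopy. At an interior extremum of $u$ along the lifted curve, $c_s\perp Du$, so $|\mathcal Du|\le C_0$ by \eqref{level}. The range of $u$ therefore expands with speed at most $C_0$. So the lift persists up to $\tau=2\log(4/\theta)$.
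\end{proof}

\section{Backward extension of flat sheets.}\label{sheets}

Write points of $\R^{n+1}$ as $(x,z)\in\R^n\times\R$. A \emph{sheet} over $U\subset\R^n\times\R$ is a continuous map which assigns to $(x,t)\in U$ a point of $\cN$ with $u=t$, $F=(x,h(x,t))$ and $\nu_z\ne0$. It is an \emph{upper} sheet if $\nu_z>0$ and a \emph{lower} sheet if $\nu_z<0$. A sheet is a local inverse of the map $(x,u)$, so two sheets over a connected set coincide if they share a point. When $|Dh|\le1$, the speed $v=|h_t|>0$ satisfies
\begin{equation}\label{speed}
v_t=a^{ij}v_{ij}+B^iv_i,\qquad |D^2h|\le Cv,
\end{equation}
where $a^{ij}=\delta_{ij}-h_ih_j/(1+|Dh|^2)$ and $|B|\le C|Dh||D^2h|$.

Given $q\in\cN$, take coordinates with $F(q)=0$, $\nu(q)=e_{n+1}$ and $u(q)=0$. We call $q$ \emph{$\sigma$-regular} if there is a sheet through $q$ over $B_\sigma\times(-\sigma^2,0]$ with $|Dh|\le1$ and $|D^2h|\le1/\sigma$. The following takes the place of the halfspace convergence of Haslhofer and Kleiner \cite{HK}, whose proof needs interior balls.

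\begin{proposition}\label{back}
For every $\Lambda>1$ there are $\delta>0$ and $C$ such that if $q$ is $\sigma$-regular and $\sigma H(q)\le\delta$, then its sheet extends over $B_{\Lambda\sigma}\times[-\Lambda\sigma^2,-\sigma^2/\Lambda]$, and there
\begin{equation}\label{backest}
\sigma^{-1}|h|+|Dh|+\sigma|D^2h|\le C\sigma H(q).
\end{equation}
\end{proposition}

\begin{proof}
Take $\sigma=1$ and a sequence with $H(q_i)\to0$. It suffices to show that the sheets extend over any compact subset of $\R^n\times(-\infty,0)$ for large $i$, and tend smoothly to $0$. Indeed, the Harnack inequality for \eqref{speed} then gives $v\le CH(q)$ on the stated cylinder and on $\{|x|^2\le|t|\le\frac14\}$. This bounds $D^2h$. We bound $h$ and $Dh$ by integrating $v\le CH(q)$ and $|Dv|\le CH(q)|t|^{-1/2}$ along $x=0$.

By the strong maximum principle and \eqref{speed}, the sheets tend to $0$ on compact subsets of $B_1\times(-1,0)$.

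\smallskip
\noindent\emph{Claim.} There is $\Lambda_0$ such that upper sheets over $B_1\times[0,\Lambda_0]$ which tend smoothly to $0$ eventually extend over $B_2\times[-2,1]$, and tend to $0$ there.
\smallskip

Applied at a small scale $\kappa$, the Claim extends the convergence from compact subsets of $B_R\times(t',t'')$ to those of $B_{R+\kappa}\times(t'-\kappa^2,t''-\Lambda_0\kappa^2)$. With $O(1/\kappa)$ steps we can increase $R$ as much as we like, at a cost $O(\kappa)$ in $t''$. This gives $\R^n\times(-1,0)$. Repeated steps with a fixed $\kappa$ then give all earlier times.

To prove the Claim we choose $R$ large, $K$ large, $\theta$ small and $\Lambda_0$ large, in this order. Let $o$ be the point of the sheet over $(0,0)$.

We first find a flat point at an earlier time. Let $\delta_i\to0$ so slowly that
\[
\psi=\delta_i^{-2}(H+1-\nu_z)+\delta_i^{-1}z^2+|F|^2+(2n+1)t
\]
satisfies $\psi(o)<1$. With $\Box=\partial_t-\Delta$ we have
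\[
\Box H\ge0,\quad \Box(1-\nu_z)\ge-C_0^2H^2,\quad \Box z^2\ge-4(1-\nu_z),\quad\Box|F|^2=-2n .
\]
So $\Box\psi>0$ on $\{\psi<1,\,-10\le t\le0\}$ for large $i$. On the component of $o$ in this set, $\psi$ therefore attains its minimum at a point $o'$ with $t=-10$. At $o'$ the quantities $H$, $1-\nu_z$ and $z$ tend to $0$, and $|F|^2\le20n+11$ on the whole component. Hence the exterior ball $\mathcal B$ of $o'$ has image converging to $\{z>0\}$, and $u\le-10$ on $\mathcal B$.

Let $\cC$ be the component of $o$ in $\{u\le1,\ |F|<2R\}$. It contains $\mathcal B\cap\{|F|<2R\}$. We show that for large $i$,
\begin{equation}\label{trap}
\cC\cap\{z\ge\theta\}\subset\mathcal B,\qquad \cC\cap\{z\le-\theta\}=\emptyset .
\end{equation}
We take $\Lambda_0$ so large that the two uses of Lemma \ref{curve} below produce paths in $\{u<\Lambda_0\}$.

Let $y\in\cC$ have $z\ge\theta$, and let $y'\in\mathcal B$ have the same image. By Lemma \ref{curve}, $y'$ and $y$ are joined by a path whose image stays within $\theta/2$ of $F(y)$. By uniqueness of lifts $y=y'$.

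Next suppose $y\in\cC$ has $z\le-\theta$, and let $y'\in\mathcal B$ have image $-F(y)$. Join $y'$ to $y$ by a path whose image is within $\theta'=\theta/(20R)$ of the segment. This image meets $\{|z|\le\theta'\}$ only over $B_{1/2}$, so it crosses the graph of $h(\cdot,\Lambda_0)$. By Lemma \ref{ball}, the region $\{|x|<1,\ h(x,\Lambda_0)\le z\le1\}$ lifts along vertical segments starting from the sheet. The segment over $x=0$ passes through $o$ and then lies in $\cC$. So by the first part of \eqref{trap}, this lift agrees with $\mathcal B$ where $z\ge\theta'/2$. The path stays in the union of these two lifts until its image first meets the graph. At that point $u=\Lambda_0$, a contradiction. This proves \eqref{trap}.

For $-10<t\le1$ the sets $\Sigma_t=\cC\cap\{u=t\}$ form a properly immersed flow in $B_{2R}$, and $|z|<\theta$ on them by \eqref{trap}. By \eqref{basic} there is $t\in(-10,-9)$ for which the part of $\Sigma_t\cap B_R$ with $H>K$ has area at most $CR^n/K^2$. At each remaining point of $\Sigma_t\cap B_R$, the exterior tangent ball of radius $\alpha/K$ lies in $\cC$, hence in $\{z>-\theta\}$. Thus $\nu_z\ge1-2\theta K/\alpha$ there. Moreover the projection to $\R^n$ is injective on these points. Indeed, the upward vertical segments from two of them with the same $x$ reach $z=\theta$ inside their exterior balls, and so agree by \eqref{trap}. On each segment $u=t$ only at the starting point, so the two points coincide.

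It follows from the local monotonicity formula \cite{E} that the Gaussian density ratios of $\Sigma_t$ at small scales, with centers in $B_4\times[-4,1]$, are at most $1+\e$. Here $\e$ is as small as we wish, by the choice of $R,K,\theta$. White's local regularity theorem \cite{Wh05} now gives a universal curvature bound in $B_3\times[-3,1]$. Since $|z|<\theta$, the flow over $B_2\times[-2,1]$ consists of graphs with small gradient, and one of these extends our sheet. It tends to $0$ by the strong maximum principle and \eqref{speed}.
\end{proof}

\begin{corollary}\label{chain}
There is $C_1$ such that if $q$ is $\sigma$-regular, $k\in\mathbb N$ and $C_1^k\sigma H(q)\le1$, then its sheet extends to $B_{\sqrt k\sigma}\times[-2\sigma^2,-\sigma^2]$, where \eqref{backest} holds with $C=C_1^k$.
\end{corollary}

\begin{proof}
Divide the segment from $(0,0)$ to a point of this cylinder into $k$ equal parts. Apply Proposition \ref{back} successively at the points of division, with $\Lambda=10$ and scale $\sigma/\sqrt k$. Each new point is $(\sigma/\sqrt k)$-regular. At each step $H$ grows by at most a fixed factor, and the normal turns by at most $C\sigma H$. The continuation depends continuously on the endpoint, so it defines a sheet.
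\end{proof}

\section{The speed of a thin fold.}\label{fold}

In this section the flow exists at time $0$. We are given an upper sheet $h_+$ and a lower sheet $h_-$ over a ball at a time $t_0<0$, and a number $b>0$, with $|Dh_\pm|\le1$ and $8bH\le\alpha$ on both sheets. By Lemma \ref{ball}, the vertical segments of length $4b$ above the upper sheet and below the lower sheet lift, with $u<t_0$ off the sheets. We do not assume that $h_-<h_+$.

Call $x$ \emph{swept} if $h_-(x)<h_+(x)$ and the vertical segment between these heights has a lift in $\{u<0\}$ joining the two sheets. Let $S(x)$ be the maximum of $u$ on this lift, and put $S(x)=0$ if $x$ is not swept. As time varies, the upper sheet traces a lift of the vertical line with $u_z<0$, and the lower sheet one with $u_z>0$. Therefore, if the sheets exist over $x$ for an interval of negative times, $S(x)$ does not depend on the choice of $t_0$ in it, and
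\begin{equation}\label{gap}
S(x)<0\quad\Longrightarrow\quad h_-(x,t)<h_+(x,t)\ \text{ throughout the interval.}
\end{equation}

\begin{lemma}\label{upper}
There is $C$ such that if $0<\eta\le\frac1{10}$ and $|h_\pm|\le b$ on the ball of radius $|x_1-x_0|+Cb/\eta$ about $x_0$, then
\begin{equation}\label{lip}
S(x_1)\le S(x_0)+(1+\eta)^2\frac{2b}\pi|x_1-x_0|+\frac{Cb^2}\eta .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $x_0=0$ and that the right side is negative. Then the axis $\{0\}\times[-b,b]$ lifts, with $u\le S(0)$. We extend this lift along horizontal rays. Put $a=(1+\eta)2b/\pi$, and for constants $m,t'$ define on $|z|\le b$
\[
\Phi(x,z)=t'+m\Big(a|x|+a^2\log\frac{\cos(z/a)}{\cos(b/a)}\Big).
\]
On $D\Phi^\perp$ the eigenvalues of $D^2\Phi$ are $-m$ and $ma/|x|$, the latter $n-1$ times.

Suppose the cylinder $Z=\{|x|\le R_0,\ |z|\le b\}$ lifts with $u<t'$, and that
\[
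m>C_0\qquad\text{or}\qquad m-(n-1)ma/R_0>1 .
\]
We claim that for $t<0$ the set $Z\cup\{\Phi\le t\}$ lifts with $u<\Phi$, provided it lies over the given ball. As $t$ increases, the lift continues for as long as this inequality holds. A first point with $u=\Phi=t$ is not in $Z$. Nor is it on the faces $z=\pm b$, since there the lift agrees with the one given by the sheets and $u\le t_0$. At such a point $Du=\lambda D\Phi$ with $\lambda\ge1$, and $D^2u\le\lambda D^2\Phi$ on $D\Phi^\perp$. This contradicts \eqref{level}, and the claim follows.

Use the claim first with $R_0=0$, $m=2C_0$ and $t'=S(0)+b^2$. Since $\cos(b/a)\ge\eta/C$, the cylinder of radius $2na/\eta$ lifts with $u<S(0)+Cb^2/\eta$. Use it again with this cylinder and $m=1+\eta$. We find that $\{x_1\}\times[-b,b]$ lifts, with $u$ at most the right side of \eqref{lip}. This lift contains the points of both sheets, and $u<t_0$ on it for $z>h_+$ and for $z<h_-$. Since $u_z$ has opposite signs at the two sheets, we get $h_-(x_1)<h_+(x_1)$. So $x_1$ is swept and \eqref{lip} holds.
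\end{proof}

For the opposite inequality we must show that the sheets stay in place until the fold arrives.

\begin{lemma}\label{lower}
There are $\eta_0>0$ and $C$ with the following property. Let $\eta\le\eta_0$. Suppose that $|h_\pm\mp b|\le\eta b$ on $B_{5R}(x_0)$ and
\[
b\le\eta^2R,\qquad e^{-R^2/(32n|t_0|)}\le\eta,\qquad t_0+5bR\le S(x_0)\le-3bR .
\]
Then for $\varrho=R/(2\sqrt n)$ there is $x_1$ with $|x_1-x_0|\le\varrho$ and
\[
S(x_1)\le S(x_0)-(1-C\eta)\frac{2b}\pi\varrho .
\]
\end{lemma}

\begin{proof}
Let $x_0=0$. By Lemma \ref{upper}, all of $B_{2R}$ is swept, and $|S(x)-S(x')|\le b|x-x'|+Cb^2$ on $\overline B_R$. So $B_{2R}\times[-2b,2b]$ lifts. We regard $u$ as a function on this cylinder; then $S=\max_zu$. For a large constant $C_2$ put
\[
t_1=\min_{\overline B_\varrho}S-2C_2b^2,\qquad \omega(x)=t_1-2b(|x|-\varrho)_+ .
\]
For small $\eta_0$ we have $t_0\le\omega\le S-C_2b^2$ on $\overline B_R$. Let
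\[
X=\{(x,z):|x|\le R,\ |z|\le2b,\ u\le\omega(x)\}.
\]

\emph{Step 1. There is $K$ such that each $y=(x,z)$ with $|x|\le R$ is joined to one of the faces $z=\pm2b$ by a path in $\{u\le u(y)\}$ lying over $B_{Kb}(x)$.}

Suppose the component of $y$ in this set misses both faces. Its level sets then form a proper flow in $B_{Kb}(x)\times\R$ which reaches $y$. By the local monotonicity formula, this flow has area at least $c(Kb)^n$ over $B_{Kb/2}(x)$ during an earlier time interval of length $c(Kb)^2$. By \eqref{basic} it has a point there with $H\le C/(Kb)$. For large $K$ this point has an exterior tangent ball of radius $5b$. The part of that ball in $|z|\le2b$ belongs to the component and meets a face, a contradiction.

Since $u>t_0$ just inside the sheets, Step 1 also shows that $u>t_0$ everywhere between them over $\overline B_R$.

\emph{Step 2. No component of $X$ meets both faces.}

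Otherwise Step 1 and connectedness give $x\in\overline B_R$ and a path from one face to the other which lies over $B_{2Kb}(x)$ and has $u\le\omega(x)+b^2$. By adding segments in the faces we get a family of such paths from $(x',2b)$ to $(x',-2b)$, where $x'\in x+[-b,b]^n$. Lemma \ref{curve} replaces it by a continuous family with $u\le\omega(x)+Cb^2$, each path lying within $b/2$ of its vertical segment. By the Poincar\'e--Miranda theorem the new paths cover $\{x\}\times[-2b,2b]$. Hence $S(x)\le\omega(x)+Cb^2$, which is false if $C_2>C$.

\emph{Step 3. The sheets have hardly moved by time $t_1$.}

Let $\mu=R/(8\sqrt n|t_0|)$ and
\begin{align*}
\beta(x,t)=2\eta b&+8b\,e^{2\mu^2(t-t_0)-\mu R/\sqrt n}\sum_{j=1}^n\cosh(\mu\, x\cdot e_j)\\
&+4b\exp\Big(\frac{\sqrt{(4nb)^2+|x|^2}-\varrho}{5b}+\frac{t-t_1}{10b^2}\Big).
\end{align*}
This function is convex in $x$, increasing in $t$, and satisfies $\beta_t>\Delta\beta$. For $t\ge t_0$ it exceeds $3b$ when $|x|=R$, and also when $|x|\ge\varrho$ and $t=\omega(x)$.

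Let $P$ be a component of $X$ which misses the bottom face. We claim that $z>b-\beta(x,u)$ on $P\cap\{u\ge t_0\}$. Points of $P$ with $u=t_0$ lie on the upper sheet and satisfy this. If the claim fails, take a point of failure with the least value $t$ of $u$. By the properties of $\beta$, all nearby points with $u\le t$ belong to $P$. So the flow is locally a graph $h$ which touches $b-\beta$ from above for the first time. There $-\beta_t\ge h_t=a^{ij}h_{ij}\ge-\Delta\beta$, a contradiction.

The same argument, reflected, applies to components missing the top face. Now $\beta(x,t_1)\le C\eta b$ for $|x|\le\varrho'=\varrho-b/\eta$. By Step 2 we conclude that
\[
u>t_1\quad\text{on }\ \overline B_{\varrho'}\times[-\tfrac\pi2a,\tfrac\pi2a],\qquad\text{where } a=(1-C\eta)\frac{2b}\pi .
\]

\emph{Step 4. Conclusion.} Consider
\[
\Psi=t_1+\frac1{1+2\eta}\Big(a\varrho'-a\sqrt{(na/\eta)^2+|x|^2}+a^2\log\cos\frac za\Big).
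\]
The set $\{\Psi\ge t_1\}$ is a compact subset of the cylinder of Step 3, so $u>\Psi$ on its boundary. Where $D\Psi\ne0$ we have
\[
\tr\big(D^2\Psi|_{D\Psi^\perp}\big)\ge-\frac1{1+2\eta}\Big(\eta+\frac{k^2\sec^2(z/a)}{k^2+a^2\tan^2(z/a)}\Big)>-1,
\]
because $k=(1+2\eta)|D_x\Psi|\le a$. By \eqref{level}, and since $Du\ne0$, the function $u-\Psi$ has no interior minimum. Thus $S(0)\ge u(0,0)>\Psi(0,0)$. As $b\le\eta^2R$, this proves the lemma.
\end{proof}

\section{A rigidity theorem for the eikonal equation.}\label{eik}

In the limit, Lemmas \ref{upper} and \ref{lower} will give the two conditions in \eqref{eikonal} below, with $\pi G$ the gap between the sheets.

\begin{proposition}\label{rigid}
Let $2\le n\le9$, and let $Q$ be a symmetric matrix with either $Q=0$ or $\tr Q<0$. Let $G:\R^n\to[-\infty,\infty)$ be such that $G-\frac12Qx\cdot x$ is concave. Let $\cS\le0$ be locally Lipschitz on $\R^n$, with $\Omega=\{\cS<0\}$ nonempty. Suppose that on $\Omega$ the function $G$ is smooth and positive and
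\begin{equation}\label{eikonal}
|D\cS|\le G,\qquad \min_{\overline B_\varrho(x)}\cS\le\cS(x)-\varrho\, G(x)+o(\varrho)
\end{equation}
locally uniformly. Then $Q=0$. Moreover every $x\in\Omega$ is the initial point of a geodesic $\gamma:[0,\infty)\to\Omega$ of the metric $G^2|dx|^2$, with $|\gamma'|=1$, such that
\begin{equation}\label{ray}
\cS(\gamma(\ell))=\cS(x)-\int_0^\ell G(\gamma),\qquad \{y:(y-x)\cdot\gamma'(0)>0\}\subset\Omega .
\end{equation}
\end{proposition}

\begin{proof}
Iterate the second condition in \eqref{eikonal} and let $\varrho\to0$. The resulting polygons stay in the closed set $\{\cS\le\cS(x)\}\subset\Omega$. By the first condition, a subsequence converges to a unit speed path $\gamma$ satisfying the identity in \eqref{ray}, and $\gamma$ minimizes $\int G$ among paths in $\Omega$. So it is smooth and $(G\gamma')'=DG$.

Write $DG=G'\gamma'+N$ along $\gamma$, where $N\perp\gamma'$ and primes denote $d/d\ell$. Then $\gamma''=N/G$ and
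\begin{equation}\label{gpp}
G''=D^2G(\gamma',\gamma')+|N|^2/G .
\end{equation}
If $E$ is a parallel unit section of the normal bundle of $\gamma$, the second variation of $\int G$ in the direction $\varphi E$ is
\[
\int G\varphi'^2+\big(D^2G(E,E)-2(N\cdot E)^2/G\big)\varphi^2 .
\]
Summing over a frame gives, for $\varphi$ with compact support in $(0,\infty)$,
\begin{equation}\label{second}
0\le\int(n-1)G\varphi'^2+\Big(\Delta G-D^2G(\gamma',\gamma')-\frac{2|N|^2}G\Big)\varphi^2 .
\end{equation}

Suppose $\tr Q<0$. We use \eqref{gpp} and $\Delta G\le\tr Q$, and integrate by parts. Take $\varphi=\ell^{-1/2}\chi(K^{-1}\log\ell)$ with $0\ne\chi\in C_c^\infty(1,2)$. Since $0<G(\gamma(\ell))\le C\ell^2$ for $\ell\ge1$, we obtain as $K\to\infty$
\begin{equation}\label{hardy}
\begin{aligned}
0&\le\int G\big((n-1)\varphi'^2-(\varphi^2)''\big)+(\tr Q)\varphi^2\\
&=\Big(\frac{n-1}4-2\Big)\int\frac{G\varphi^2}{\ell^2}+K\tr Q\int_1^2\chi^2+O(1).
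\end{aligned}
\end{equation}
This is impossible for $n\le9$. Thus $Q=0$ and $G$ is concave.

In particular $G(\gamma(\ell))\le C(1+\ell)$. Let $\varphi$ now equal $1$ on $[0,R]$, equal $2-\log\ell/\log R$ on $[R,R^2]$, and vanish afterwards. Then $\int G\varphi'^2\to0$ as $R\to\infty$. Cutting $\varphi$ off near $0$ and using concavity in \eqref{second}, we get $\int_0^\infty|N|^2/G<\infty$. By \eqref{gpp}, $G'$ then has a limit at infinity which is less than $+\infty$, and this limit is nonnegative because $G>0$.

Fix $\xi$ with $\xi\cdot\gamma'(0)>0$, and let $\gamma_\lambda=\gamma+\lambda\varphi\xi$ on $[0,R^2]$, for $0\le\lambda\le1$. If $\gamma_\lambda$ lies in $\Omega$, concavity gives
\begin{align*}
\int G(\gamma_\lambda)|\gamma_\lambda'|&\le\int(G+\lambda\varphi\,DG\cdot\xi)\big(1+\lambda\varphi'\gamma'\cdot\xi+\tfrac12\lambda^2\varphi'^2|\xi|^2\big)\\
&\le\int G-\lambda G(x)\,\xi\cdot\gamma'(0)+\lambda^2I,
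\end{align*}
where we used $(G\gamma')'=DG$, and
\[
I=\int\varphi\varphi'G'(\gamma'\cdot\xi)^2+C\int\big(|\varphi'||N|+(G+|G'|)\varphi'^2\big).
\]
The first integral is at most $o(1)$ as $R\to\infty$, since $\varphi'\le0$ and $\lim G'\ge0$. The second tends to $0$ by the Cauchy--Schwarz inequality. So for large $R$, independent of $\lambda$, the weighted length of $\gamma_\lambda$ is at most $\cS(x)-\cS(\gamma(R^2))$. As $\gamma_\lambda$ ends at $\gamma(R^2)$, it follows that $\cS\le\cS(x)$ along all of $\gamma_\lambda$. The set of $\lambda$ for which $\gamma_\lambda\subset\Omega$ is therefore both open and closed. Hence $x+\xi=\gamma_1(0)\in\Omega$.
\end{proof}

\section{Proof of Theorem \ref{main}.}\label{proof}

Let the flows $F_i$ of \eqref{blowup} converge to a nonflat flow $\partial\cK_t$, $t\le0$, where the $\cK_t$ are convex and lie in a slab. Their union is an open slab \cite{Wang}, which we normalize to be $\{|z|<\pi/2\}$. We suppose for contradiction that the limit is not a grim cylinder. Constants below do not depend on $i$, and we usually omit this index.

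\subsection*{The corner}
Let $u_\infty$ be the arrival time of the limit, extended by $0$ on $\cK_0$. Hamilton's Harnack inequality \cite{Ham} for ancient solutions says that $u_\infty$ is concave. So $S_\infty(x)=\max_zu_\infty(x,z)$ is concave as well. The barrier in the proof of Lemma \ref{upper} applies directly to $u_\infty$, which tends to $-\infty$ at $z=\pm\pi/2$. Thus $S_\infty$ satisfies \eqref{lip} with $b=\pi/2$.

It follows that for large $|t|$, the part of $\partial\cK_t$ over $B_{|t|/2}$ consists of the graphs of a concave function $h_+^\infty$ and a convex function $h_-^\infty$. These are bounded, so their gradients are $O(1/|t|)$ on $B_{|t|/4}$. Also $h^\infty_\pm(0,t)\to\pm\pi/2$. With interior estimates this gives
\begin{equation}\label{limitflat}
|h_\pm^\infty\mp\tfrac\pi2|+|t|^{1/2}|Dh_\pm^\infty|+|t||D^2h_\pm^\infty|\to0\quad\text{as }t\to-\infty,
\end{equation}
uniformly for $|x|\le|t|^{3/4}$. On compact sets these graphs are limits of sheets of $F_i$. The functions $S$ defined by those sheets converge locally uniformly to $S_\infty$, since compact vertical segments in $\{-\infty<u_\infty<0\}$ lift for large $i$.

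\begin{lemma}\label{corner}
The function $S_0(x)=\lim_{d\to\infty}S_\infty(dx)/d$ is $1$-Lipschitz, and there are distinct unit vectors $w_1,w_2$ with $S_0(x)\le-w_j\cdot x$ for all $x$ and $j=1,2$.
\end{lemma}

\begin{proof}
The function $S_0\le0$ is concave and homogeneous, and it is $1$-Lipschitz by \eqref{lip}. Let $x$ be a point of differentiability with $S_0(x)<0$. By \eqref{limitflat} we may apply Lemma \ref{lower} at $dx$, with $t_0=-d^{3/2}$ and $R$ a small multiple of $d$. Letting $i\to\infty$ and then $d\to\infty$ shows that $w=-DS_0(x)$ is a unit vector. By concavity $S_0(y)\le-w\cdot y$ for all $y$, with equality at $x$.

If there is no such $w$, then $S_0=0$. In that case $\cK_t$ projects onto $\R^n$ for large $|t|$, and the limit is flat. If there is just one, then $S_0(y)=-(w\cdot y)_+$. The projection of $\cK_t$ then contains a halfspace, so $\cK_t$ is the product of $\R^{n-1}$ with an unbounded planar region. A noncompact nonflat convex ancient flow of curves is a grim reaper \cite{BLT2}, contrary to our assumption.
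\end{proof}

The convex hull of the two halfspaces $\{w_j\cdot x>0\}$ is $\R^n$. We fix a finite set $\cE$ of unit vectors in their union, such that $0$ is interior to the convex hull of $\cE$.

\subsection*{Two scales}
Fix a large $\sigma$. Let $p_\pm\in M$ be the points of the two sheets over $x=0$ at time $-\sigma^2$. Write $\tau=-t$, and let $\rho$ be the largest number such that for $\sigma^2\le\tau\le\rho^2$,
\begin{equation}\label{stop}
\tau H(p_\pm)\le1,\qquad\tau^{1/2}|\nu(p_+)+\nu(p_-)|\le1,\qquad|F(p_+)-F(p_-)|\le4 .
\end{equation}
By \eqref{limitflat} these inequalities are strict on the limit flow, so $\rho\to\infty$. On the other hand $H\ge H_0/\lambda_i$ gives $\rho^2\le\lambda_i/H_0$. So $\rho$ tends to zero in the original units, and equality holds somewhere in \eqref{stop} at $\tau=\rho^2$.

The points $(p_\pm,-\tau)$ are $\tau^{1/2}$-regular for $\sigma^2\le\tau\le\rho^2$. For $\tau\le2\sigma^2$ this follows from \eqref{limitflat}. Proposition \ref{back} and \eqref{stop} carry it from $\tau$ to $2\tau$, provided $\sigma$ is large. They also give $|\partial_t\nu|=|\nabla H|\le C\tau^{-3/2}$ at $p_\pm$.

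Rotate so that $\nu(p_+,-\rho^2)=e_{n+1}$. Then $|\nu(p_\pm)\mp e_{n+1}|\le C\tau^{-1/2}$. In particular the rotations may be taken to tend to the identity, and the limit flow is unchanged. The points $F(p_\pm)$ have $|x|\le C/\sigma\le\frac1{10}$, and their heights are bounded since they move apart as $\tau$ increases. Now apply Corollary \ref{chain} at $(p_\pm,-\tau/2)$ with $k$ comparable to $1+|x|^2/\tau$. For a small $c>0$ we get an upper sheet $h_+$ and a lower sheet $h_-$ over
\[
\cP=\{2\sigma^2\le\tau\le2\rho^2,\ |x|^2\le c\,\tau\log\tau\}
\]
which satisfy
\begin{equation}\label{rough}
|h_\pm|+\tau^{1/2}|Dh_\pm|+\tau|D^2h_\pm|\le Ce^{C|x|^2/\tau}\le C\tau^{1/10}.
\end{equation}
We define $S$ by means of these sheets, and set
\[
r=\sup\{s\le\rho:\ S(s'w)<0\text{ for all }w\in\cE\text{ and }\sigma\le s'\le s\}.
\]
If $\sigma$ is large then $r\to\infty$, by Lemma \ref{corner}.

\subsection*{Decay between the scales}
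Our aim is to carry the corner from scale $1$ to scale $r$. This requires errors which are summable over dyadic scales. We get them from the fact that swept points surround the origin.

\begin{lemma}\label{decay}
There are $a\in(0,\frac12)$, $c_1>0$, $\tau_0$, and numbers $z_i$ and $b=b_i\to\pi/2$, such that with $\e(d)=d^{-a}+(d/r)^{1/2}$,
\[
|h_\pm-z_i\mp b|\le C\e(\tau^{1/2})\,e^{|x|^2/\tau}
\]
on $\cP_1=\{\tau_0\le\tau\le r^2,\ |x|^2\le c_1\tau\log\tau,\ |x|\le r/2\}$.
\end{lemma}

\begin{proof}
Let $v$ be the speed of either sheet. By \eqref{rough}, the coefficients in \eqref{speed} satisfy $|a^{ij}-\delta_{ij}|+\tau^{1/2}|B|\le C\tau^{-4/5}$ on $\cP$. We first show that for some $\kappa>0$,
\begin{equation}\label{subgauss}
v\le C\tau^{-1}e^{(1-2\kappa)|x|^2/4\tau}\quad\text{on }\cP_1 .
\end{equation}
By \eqref{rough} we may assume $|x|^2\ge\tau$. There is $w\in\cE$ with $w\cdot x\ge c'|x|$, where $c'>0$ depends only on $\cE$. For large $\tau_0$ the point $y=(w\cdot x)w$ is swept, and $|x-y|^2\le(1-c'^2)|x|^2$. Choose $\theta$ and $\kappa$ with $(1-c'^2)/(1-2\theta)\le1-2\kappa$. Then choose $c_1$ so small that all the points used below lie in $\cP$.

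The gap $h_+-h_-$ at $y$ is positive by \eqref{gap}. It decreases in time, and it is at most $C$ at time $-|x|^2$ by \eqref{rough}. So there is $t'\in[-2\theta\tau,-\theta\tau]$ with $v(y,t')\le C/\tau$. Put $\xi=(y-x)/(2(t'+\tau))$ and
\[
\tilde v(x',s)=v(x+2s\xi+x',\,s-\tau)\,e^{\xi\cdot x'+|\xi|^2s},\qquad|x'|\le\tau^{1/2},\quad -\tau\le s\le t'+\tau .
\]
This transformation preserves the heat equation. Since $\tau|\xi|^2\le C\log\tau$, the function $\tilde v$ solves a uniformly parabolic equation whose coefficients are bounded at scale $\tau^{1/2}$. The Harnack inequality gives $\tilde v(0,0)\le C\tilde v(0,t'+\tau)$, that is
\[
v(x,-\tau)\le Cv(y,t')\,e^{|x-y|^2/4(t'+\tau)} .
\]
This proves \eqref{subgauss}.

Let $\zeta=(1-\kappa)|x|^2/4\tau$ and $W_m=\tau^{-m}(K+e^\zeta)$, where $\frac12\le m\le2$. For $K$ large,
\[
(\partial_t-\Delta)W_m\ge\tau^{-m-1}\big(Km+(\kappa\zeta-\tfrac n2)e^\zeta\big)\ge\tfrac\kappa2\,\tau^{-m-1}(1+\zeta)e^\zeta .
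\]
So $W_m$ is a supersolution of \eqref{speed} on $\cP_1$ if $\tau_0$ is large. By \eqref{subgauss}, we have $v\le CW_{1+a/2}$ where $|x|^2=c_1\tau\log\tau$, with $a=\kappa c_1/2$. Likewise $v\le Cr^{-1}W_{1/2}$ where $|x|=r/2$ or $\tau=r^2$. The maximum principle yields
\begin{equation}\label{vdecay}
\tau v\le C\big(\tau^{-a/2}+\tau^{1/2}/r\big)e^{|x|^2/4\tau}\quad\text{on }\cP_1 .
\end{equation}
By \eqref{speed} the same bound holds for $\tau|D^2h_\pm|$.

Interior estimates bound $Dv$ on $x=0$. Integrating from $\tau=r^2$, where $|Dh_\pm|\le C/r$, gives $\tau^{1/2}|Dh_\pm(0,-\tau)|\le C\e(\tau^{1/2})$. Let $z_i\pm b$ be the values of $h_\pm(0,-\tau)$ at the $\tau$ which minimizes $\e(\tau^{1/2})$. Integrating \eqref{vdecay} from this time in either direction gives $|h_\pm(0,-\tau)-z_i\mp b|\le C\e(\tau^{1/2})$. The stated estimate now follows from Taylor's formula. Letting $i\to\infty$ and then $\tau\to\infty$ in it, we see from \eqref{limitflat} that $b\to\pi/2$.
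\end{proof}

Suppose $\e(d)$ is small. Take $\tau=d^2/(c_2\log(1/\e(d)))$ with $c_2$ small. Then $B_{10d}\times\{-\tau\}\subset\cP_1$, and Lemma \ref{decay} gives $|h_\pm-z_i\mp b|\le\e(d)^{1/2}$ on this set. So Lemmas \ref{upper} and \ref{lower} apply, after a vertical translation, with $t_0=-\tau$, $R=d/20$ and $\eta=\eta(d)=\e(d)^{c_3}$ for a small $c_3>0$. Write $k=2b/\pi\to1$ and $c_*=1/(40\sqrt n)$. Lemma \ref{upper} gives
\begin{equation}\label{one}
|S(x)-S(x')|\le k|x-x'|+C\eta(d)d\qquad\text{for }x,x'\in B_{2d}.
\end{equation}
As $S(0)$ is bounded, $S\ge-Cd$ on $B_{2d}$. So by Lemma \ref{lower}, if $|x|=d$ and $S(x)\le-d/2$, there is $x'$ with
\begin{equation}\label{two}
|x'-x|\le c_*d,\qquad S(x')\le S(x)-kc_*d+C\eta(d)d .
\end{equation}

\begin{lemma}\label{persist}
There is $c_4>0$ such that for small $\delta>0$ and $w=w_1,w_2$,
\[
\limsup_{i\to\infty}\frac{S(\delta rw)}{\delta r}\le-1+C\delta^{c_4}.
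\]
\end{lemma}

\begin{proof}
Let $\e_0>0$ be small. By Lemma \ref{corner}, if $d_0$ is large then $x_0=d_0w$ satisfies $S(x_0)-S(0)\le-kd_0+\e_0d_0$ for all large $i$. Define $x_1,x_2,\dots$ successively by \eqref{two}, and stop when $d_j=|x_j|$ first exceeds $\delta r$. Put
\[
E_j=\e_0d_0+\sum_{l\le j}\eta(d_l)d_l .
\]
Summing \eqref{two} and using $d_j\le d_0+c_*\sum_{l<j}d_l$, we get
\begin{equation}\label{sum}
S(x_{j+1})-S(0)\le-k(1+c_*)d_j+CE_j .
\end{equation}
With \eqref{one} this gives $0\le(1+c_*)d_j-d_{j+1}\le CE_j$. By induction $E_j/d_j$ stays small, $d_{j+1}\ge(1+c_*/2)d_j$ and $S(x_{j+1})\le-d_{j+1}/2$. So the construction does continue. From
\[
(d_{j+1}-d_j)^2+d_jd_{j+1}\Big|\frac{x_{j+1}}{d_{j+1}}-\frac{x_j}{d_j}\Big|^2=|x_{j+1}-x_j|^2\le c_*^2d_j^2
\]
we see that the direction of $x_j$ changes by at most $C(E_j/d_j)^{1/2}$ in one step. Since the $d_j$ grow geometrically,
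\[
\sum_j(E_j/d_j)^{1/2}\le C\e_0^{1/2}+C\sum_j\eta(d_j)^{1/2}\le C\big(\e_0^{1/2}+d_0^{-c_4}+\delta^{c_4}\big)=:\e_1 .
\]
The last point thus satisfies $|x_j-d_jw|\le C\e_1d_j$, and $S(x_j)\le-(k-C\e_1)d_j$ by \eqref{sum}. Since $\delta r\le d_j\le2\delta r$, inequality \eqref{one} gives $S(\delta rw)\le-(k-C\e_1)\delta r$. Now let $i\to\infty$, $d_0\to\infty$ and $\e_0\to0$.
\end{proof}

\subsection*{The limit at scale $r$}
Apply Proposition \ref{back} at the points $(p_\pm,-sr^2)$, with $s$ small and $\Lambda$ large. Since $r\to\infty$, the functions $h_\pm(rx,r^2t)$ extend over any compact subset of $\R^n\times(-\infty,0)$ for large $i$. Along a subsequence they converge smoothly to solutions $g_\pm$ of the heat equation. The functions $v_\pm=\mp\partial_tg_\pm$ are nonnegative, and $|D^2g_\pm|\le Cv_\pm$.

A nonnegative solution of the heat equation on $\R^n\times(-\infty,0)$ has the form $\int e^{\xi\cdot x+|\xi|^2t}d\mu(\xi)$ for a measure $\mu\ge0$ (Widder's theorem, see \cite{LZ}). So $v_\pm$ is convex in $x$ and tends to a constant $m_\pm\ge0$ as $t\to-\infty$. Hence the matrix $\pm D^2g_\pm$ increases, as $t\to-\infty$, to a limit $Q_\pm$ with $|Q_\pm|\le Cm_\pm$ and $\tr Q_\pm=-m_\pm$. This limit is harmonic and bounded, so it is constant. Set
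\[
Q=\frac1\pi(Q_++Q_-),\qquad G(x)=\frac1\pi\lim_{t\uparrow0}(g_+-g_-)(x,t)\in[-\infty,\infty).
\]
Then $Q=0$ or $\tr Q<0$, and $G-\frac12Qx\cdot x$ is concave. By Lemma \ref{decay}, $G(0)=1$.

Let $U$ be the interior of the convex set $\{G>-\infty\}$. By \eqref{gap} we have $G(w/2)\ge0$ for $w\in\cE$, so $0\in U$. The functions $\pm g_\pm$ are uniformly semiconcave and decrease in $t$, so they are locally bounded over $U$ up to $t=0$. They therefore extend smoothly to $t=0$ there, and $G$ is real analytic and superharmonic in $U$.

By Lemma \ref{upper} with $t_0=-r^2$, a subsequence of $S(rx)/r$ converges locally uniformly to a locally Lipschitz function $\cS\le0$ with $\cS(0)=0$. On $\Omega=\{\cS<0\}$ we have $G\ge0$ by \eqref{gap}, so $\Omega\subset U$. If $G$ vanished at a point of $\Omega$, it would vanish nearby by the strong maximum principle, and then in all of $U$. Thus $G>0$ on $\Omega$.

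Given $x\in\Omega$, apply Lemmas \ref{upper} and \ref{lower} near $rx$, after a vertical translation. We take $b=\pi G(x)/2$, $R=\theta r$, $t_0=-\theta^3r^2$ and $\eta=\theta^{1/2}$. Letting $i\to\infty$ and then $\theta\to0$ gives \eqref{eikonal}. Moreover Lemma \ref{persist} gives
\begin{equation}\label{limitcorner}
\cS(\delta w_j)\le-\delta+o(\delta)\quad\text{as }\delta\to0,\qquad j=1,2 .
\end{equation}
So Proposition \ref{rigid} applies, and $Q=0$.

Let $\gamma$ be the geodesic in \eqref{ray} starting at $\delta w_j$. Then $\cS(\gamma(\delta))\le-2\delta+o(\delta)$ by \eqref{limitcorner}. Since $\cS$ is $(1+o(1))$-Lipschitz on $B_{2\delta}$, we have $|\gamma(\delta)|\ge2\delta-o(\delta)$. The curvature of $\gamma$ is bounded near $0$, and so $\gamma'(0)\to w_j$ as $\delta\to0$. By \eqref{ray},
\begin{equation}\label{halfspaces}
\{w_1\cdot x>0\}\cup\{w_2\cdot x>0\}\subset\Omega .
\end{equation}
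For each $t$, the concave function $g_+-g_-\ge\pi G$ is then positive on the convex hull of this union, which is $\R^n$. It is therefore constant in $x$, and by the heat equation also in $t$. Hence
\begin{equation}\label{constant}
g_+-g_-\equiv\pi,\qquad v_\pm\equiv0 .
\end{equation}

After passing to a subsequence, there are two cases. If $r<\rho$, then $S(sw)=0$ for some $w\in\cE$ and $s\in[r,r+1]$. Thus $\cS(w)=0$ for some $w\in\cE$, contradicting \eqref{halfspaces}. If $r=\rho$, then by \eqref{constant} the first two quantities in \eqref{stop} tend to $0$ at $\tau=\rho^2$, and the third is at most $\pi+\frac15+o(1)<4$. This contradicts the maximality of $\rho$, and Theorem \ref{main} is proved. \qed

\end{document}
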